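\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hscale=0.70,vscale=0.775,centering]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\LL}{\mathbb L}
\newcommand{\KK}{\mathbb K}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\tY}{\widetilde Y}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\coker}{coker}

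\title{Cohomological minimality of minimal models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth complex projective $n$-fold with nef canonical class, and let $Z$ be any smooth projective variety birational to $X$. We prove that the rational Hodge structures $H^n(X)$ and $H^{n\pm1}(X)$ embed in those of $Z$, and that the same holds in every degree if $n\le5$. In all dimensions, we show that the total Betti number of $Z$ is at least that of $X$, with equality if and only if $Z$ is itself a minimal model. The proofs combine motivic integration with a birational invariant extracted from quantum cohomology.
\end{abstract}

\maketitle

\section{Introduction}

Batyrev proved that birational Calabi--Yau manifolds have the same Betti numbers \cite{Bat99}, and Kontsevich invented motivic integration in order to show that they have the same Hodge numbers \cite{Kon95}. More generally, any two birational smooth minimal models have isomorphic rational Hodge structures; see \cite{Wan98,DL99}. Here, by a \emph{smooth minimal model} we mean a smooth complex projective variety with nef canonical class.

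The approach of de Fernex and Lau \cite{dFL21} shows clearly what is behind these results. All smooth projective models $Y$ of a function field share the same space of valuations. Each of them defines on this space a log discrepancy function $A_Y$, and the class of $Y$ is the total mass of a measure with density $\LL^{-A_Y}$. Minimal models are those for which $A_Y$ is largest. One therefore expects the theorem of Batyrev and Kontsevich to be the equality case of an inequality, saying that a minimal model has the smallest cohomology in its birational class. This question goes back at least to Wang \cite{Wan98}. Its categorical counterpart is the embedding of derived categories conjectured by Bondal--Orlov and Kawamata \cite{BO02,Kaw02}, whose most general form, where neither variety is assumed to be minimal, has recently been disproved \cite{ZZ26}.

The question is easy when there is a morphism to the minimal model. In general there is none, and since the motivic measure has no sign, integration only controls the first two degrees in which the cohomologies can start to differ. In this paper, we obtain inequalities at the opposite end, around the middle degree, and combine the two ranges.

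The main results are described next. We denote by $X$ a smooth minimal model of dimension $n$, and by $Z$ an arbitrary smooth projective variety birational to $X$.

\subsubsection*{Central cohomology}

We prove that there are embeddings of Hodge structures
\[
H^{n}(X,\Q)\hookrightarrow H^{n}(Z,\Q)
\quad\text{and}\quad
H^{n\pm1}(X,\Q)\hookrightarrow H^{n\pm1}(Z,\Q).
\]
These are the first cases of Theorem~\ref{t:central}, which gives, for every $k\ge1$ and $m\in\{n-k,\,n-k+1\}$, an embedding of Hodge structures
\[
\bigoplus_{i=0}^{k-1}H^{m+2i}(X,\Q)(i)\hookrightarrow\bigoplus_{i=0}^{k-1}H^{m+2i}(Z,\Q)(i).
\]
As in Kontsevich's theorem, the maps are not canonical.

\subsubsection*{A topological characterization}

Write $b(Y):=\sum_j b_j(Y)$ for the total Betti number. Theorem~\ref{t:characterization} states that
\[
b(X)\le b(Z),\quad\text{with equality if and only if $K_Z$ is nef.}
\]
Thus, in any birational class containing a smooth minimal model, the smooth minimal models are recognized by their rational cohomology groups. The same theorem shows that if $K_Z$ is not nef, then $Z$ has a nonzero genus zero Gromov--Witten invariant in a $K_Z$-negative class.

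\subsubsection*{Individual degrees}

If $n\le 5$, then $H^j(X,\Q)$ embeds in $H^j(Z,\Q)$ for every $j$, which settles the question in these dimensions (Theorem~\ref{t:degrees}). In higher dimensions we fall short of this. We obtain the embedding when $j\le3$ or $|j-n|\le1$, and in the Poincar\'e dual degrees. For $4\le j\le n-2$ we only control, in general, the sums displayed above.

\subsubsection*{Quantum Lefschetz operators}

By the hard Lefschetz theorem, the cohomology in the $2k$ central degrees is measured by the cokernel of the $k$-th power of an ample class. We replace the cup product with the big quantum product, and the ample class with a general Hodge class of positive degree. This can only make the cokernel smaller, and on a minimal model it does not change it. The main point is that the resulting cokernel is a birational invariant of non-uniruled varieties (Theorem~\ref{t:invariance}).

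The proof rests on Iritani's decomposition theorem for blow-ups \cite{Iri23,Iri26}. The idea of combining that theorem with weak factorization and the action of the Hodge group is due to Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY25}, who also use the fact that the quantum product does not lower degrees when the canonical class is nef. The Hodge structures attached to their atoms are defined up to Tate twists. The Lefschetz operators are what allows us to recover information on cohomological degrees. An earlier birational invariance theorem for quantum cohomology, in the Calabi--Yau case, is due to McLean \cite{McL20}.

\section{Preliminaries on quantum cohomology}

Throughout the paper, varieties are defined over $\CC$. For a smooth projective variety $Y$, we write $H(Y):=H^*(Y,\CC)$.

\subsection{Hodge group}
\label{ss:Hodge}

Every argument below involves a finite collection of smooth projective varieties. Let $V$ be the direct sum of their rational cohomologies, and let $h\colon U(1)\to \mathrm{GL}(V_{\mathbb R})$ be the action for which $h(u)=u^{p-q}$ on $V^{p,q}$. The \emph{Hodge group} $\mathbf G$ is the smallest algebraic subgroup of $\mathrm{GL}(V)$, defined over $\Q$, whose real points contain the image of $h$. It is reductive. We set $G:=\mathbf G(\CC)$.

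The group $G$ preserves each $H^j(Y)$, and its element $h(-1)$ acts there by $(-1)^j$. The space $H(Y)^G$ is spanned by the rational Hodge classes; in particular, it lies in even degrees. Hodge classes on products are also fixed, so that cup products and algebraic correspondences are $G$-equivariant.

For an irreducible representation $\rho$ of $G$ and a $G$-module $M$, we write $M_\rho:=\Hom_G(\rho,M)$.

\begin{remark}
A reader who is only interested in Betti numbers can take $G=\{\pm1\}$, acting by parity. The proofs of the statements on Betti numbers are unchanged.
\end{remark}

\subsection{Quantum product}

Let $M_Y\subset H_2(Y,\Z)/\text{torsion}$ be the monoid of effective curve classes. Fix a homogeneous basis $\phi_0=1,\phi_1,\dots,\phi_N$ of $H(Y)^G$, and let $t=\sum t_i\phi_i$. We assign degrees by
\[
\deg Q^\beta=-2K_Y\cdot\beta \quad\text{and}\quad \deg t_i=2-\deg\phi_i ,
\]
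and let $R_Y\subset \CC[[M_Y]][[t_1,\dots,t_N]]$ be the ring of finite sums of homogeneous series. This is a domain, as one sees by looking at the terms of lowest degree with respect to an ample class.

The \emph{quantum product} on $H(Y)\otimes R_Y$ is defined in terms of genus zero Gromov--Witten invariants by
\[
\int_Y(\alpha\star\alpha')\cup\gamma=\sum_{\beta\in M_Y}\sum_{l\ge0}\frac{Q^\beta}{l!}\,\langle\alpha,\alpha',\gamma,t,\dots,t\rangle_{0,\,l+3,\,\beta}.
\]
We refer to \cite{Beh97} for these invariants and their axioms. The product does not depend on $t_0$, is homogeneous, has unit $1$, and reduces to the cup product at $Q=t=0$. It is $G$-equivariant, since virtual classes are algebraic and $t$ is $G$-invariant.

Let $\eps_Y\colon H(Y)\to H^0(Y)=\CC$ be the projection, and let
\[
\fm_Y:=H^{>0}(Y)^G.
\]

\begin{lemma}
\label{l:character}
If $Y$ is not uniruled, then $\eps_Y(\alpha\star\alpha')=\eps_Y(\alpha)\,\eps_Y(\alpha')$. In particular, $H^{>0}(Y)\otimes R_Y$ is an ideal.
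\end{lemma}

\begin{proof}
The left-hand side is computed by taking $\gamma$ to be the class of a point. There are no rational curves through a very general point of $Y$, so the terms with $\beta\ne0$ vanish. The terms with $\beta=0$ give the cup product.
\end{proof}

\subsection{Blow-ups}
\label{ss:blowups}

Let $\varphi\colon\tY\to Y$ be the blow-up of a smooth connected subvariety $C$ of codimension $r\ge2$. We denote by $\iota\colon E\to\tY$ the exceptional divisor and by $p\colon E\to C$ the projection, and set $\zeta:=-E|_E$. The space $H(\tY)$ is spanned by $\varphi^*H(Y)$ and the classes
\[
e_l(\gamma):=\iota_*(\zeta^l\cup p^*\gamma),\qquad 0\le l\le r-2,\quad\gamma\in H(C).
\]

Let $q$ be a variable of degree $2(r-1)$, let $s=2(r-1)$, and let $\KK:=\CC((q^{-1/s}))$. We denote by $\tilde t=\sum\tilde t_i\tilde\phi_i$ the parameter in $H(\tY)^G$, including the coordinate $\tilde t_0$, and consider the domains
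\[
\cR:=\KK[[M_Y]][[\tilde t\,]]
\quad\text{and}\quad
\cR_z:=\CC[z]((q^{-1/s}))[[M_Y]][[\tilde t\,]].
\]
Setting $z=0$ defines a homomorphism $\cR_z\to\cR$. By the \emph{origin} we mean the locus $Q=\tilde t=0$, on which $q$ is still a variable.

The substitution $Q^{\tilde\beta}\mapsto Q^{\varphi_*\tilde\beta}q^{-E\cdot\tilde\beta}$ defines an embedding $R_{\tY}\hookrightarrow\cR$. Indeed, it is injective on monomials, and in a homogeneous series the exponent of $q$ is determined by the exponents of $Q$ and $\tilde t$.

For $a\in H(\tY)^G$, we denote by $\partial_a$ the derivative with respect to $\tilde t$ in the direction of $a$. For a divisor class $\xi$ on $Y$, we denote by $\delta_\xi$ the derivation such that $\delta_\xi Q^\beta=(\xi\cdot\beta)Q^\beta$ and $\delta_\xi q=\delta_\xi\tilde t_i=0$.

We will use the following part of \cite[Theorem~5.18]{Iri23}. The maps in that theorem are equivariant under the Hodge group (see \cite{Iri26,KKPY25}), and we have used this to restrict them to $G$-invariant parameters.

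\begin{theorem}[Iritani]
\label{t:Iritani}
There exist elements $\tau\in H(Y)^G\otimes\cR$ and $\varsigma_1,\dots,\varsigma_{r-1}\in H(C)^G\otimes\cR$, and a $G$-equivariant isomorphism of $\cR_z$-modules
\[
\Psi=(\Psi_Y,\Psi_1,\dots,\Psi_{r-1})\colon H(\tY)\otimes\cR_z\longrightarrow\big(H(Y)\oplus H(C)^{\oplus(r-1)}\big)\otimes\cR_z ,
\]
with the following properties.
\begin{enumerate}
\item\label{i:tau} The element $\tau$ is homogeneous of degree $2$, and at the origin it only involves negative powers of $q$.
\item\label{i:Jac} The Jacobian $J\colon a\mapsto(\partial_a\tau,\partial_a\varsigma_1,\dots,\partial_a\varsigma_{r-1})$ is an isomorphism of $\cR$-modules from $H(\tY)^G\otimes\cR$ to $(H(Y)\oplus H(C)^{\oplus(r-1)})^G\otimes\cR$.
\item\label{i:flat} The map $\Psi$ commutes with the quantum connections. In particular, for $\alpha\in H(\tY)$ we have
\begin{align*}
\Psi_Y(\theta\star\alpha)&=z\,\delta\Psi_Y(\alpha)+(\eta+\delta\tau)\star_\tau\Psi_Y(\alpha),\\
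\Psi_j(a\star\alpha)&=z\,\partial_a\Psi_j(\alpha)+(\partial_a\varsigma_j)\star_{\varsigma_j}\Psi_j(\alpha),
\end{align*}
where $(\delta,\theta,\eta)$ is any of the triples $(\partial_a,a,0)$, $(\delta_\xi,\varphi^*\xi,\xi)$ and $(q\partial_q,-E,0)$.
\item\label{i:asymp} At the origin, the elements $\Psi_Y(\varphi^*\alpha)-\alpha$, for $\alpha\in H(Y)$, and $\Psi_Y(e_l(\gamma))$ only involve negative powers of $q$.
\end{enumerate}
\end{theorem}

Here $\star_\tau$ is the quantum product of $Y$ evaluated at $t=\tau$. Similarly, $\star_{\varsigma_j}$ is the quantum product of $C$ at $\varsigma_j$, after a substitution of its Novikov variables. All we need to know about the latter is that it is a $G$-equivariant $\cR$-bilinear product with unit $1$.

Write $\tau=\sum\tau_i\phi_i$. Since $q$ has positive degree, property~\eqref{i:tau} implies that
\begin{equation}
\label{eq:tau-origin}
\tau_i \text{ vanishes at the origin whenever } \deg\phi_i\le2 .
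\end{equation}

\begin{lemma}
\label{l:injective}
The substitution $t_i\mapsto\tau_i$ defines an injective homomorphism $R_Y\to\cR$.
\end{lemma}

\begin{proof}
Let $F=\sum_\beta F_\beta(t)Q^\beta\in R_Y$. By homogeneity, $F_\beta$ is a polynomial in the variables $t_i$ with $\deg\phi_i\ge4$, whose coefficients are power series in the variables $t_i$ with $\deg\phi_i=2$. The substitution is therefore well defined by \eqref{eq:tau-origin}.

Write $\tau|_{Q=0}=\tau^\circ+u$, where $\tau^\circ$ is the value at the origin. By property~\eqref{i:Jac}, the components of $u$ are part of a system of formal coordinates of $\KK[[\tilde t\,]]$. If $F_\beta\ne0$, then $F_\beta(\tau^\circ+u)\ne0$, since this series is obtained from $F_\beta(u)$ by translating its polynomial variables. Now assume that $F\ne0$, and choose $\beta$ of minimal degree with respect to an ample class among those with $F_\beta\neq0$. The coefficient of $Q^\beta$ in the image of $F$ is $F_\beta(\tau^\circ+u)$, which is not zero.
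\end{proof}

\section{A birational invariant}

The purpose of this section is to define the quantum analogue of the cokernels of the Lefschetz operator, and to study how it depends on the model.

\subsection{Generic cokernels}

Let $Y$ be a smooth projective variety of dimension $n$, and let $F$ be a field containing $R_Y$. Every $a\in\fm_Y\otimes F$ acts by quantum multiplication on the $F$-vector spaces $H(Y)_\rho\otimes F$.

\begin{definition}
For an irreducible representation $\rho$ of $G$ and an integer $k\ge1$, we set
\[
d_{k,\rho}(Y):=\min_{a\in\fm_Y\otimes F}\ \dim_F\coker\big((a\star)^k\colon H(Y)_\rho\otimes F\to H(Y)_\rho\otimes F\big)
\]
and
\[
c_{k,\rho}(Y):=\sum_{n-k\le j<n+k}\dim H^j(Y)_\rho .
\]
\end{definition}

\begin{remark}
\label{r:field}
The number $d_{k,\rho}(Y)$ does not depend on $F$. Indeed, the minors of $(a\star)^k$ are polynomials in the coordinates of $a$ with coefficients in $R_Y$. As $F$ is infinite, such a polynomial vanishes at all points of $\fm_Y\otimes F$ only if it is zero.
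\end{remark}

\begin{theorem}
\label{t:invariance}
If $Y$ and $Y'$ are birational smooth projective varieties that are not uniruled, then $d_{k,\rho}(Y)=d_{k,\rho}(Y')$ for all $k$ and $\rho$.
\end{theorem}

The proof is given in Section~\ref{ss:proof}. We first compare $d_{k,\rho}$ with ordinary cohomology.

\subsection{Bounds}

\begin{proposition}
\label{p:bounds}
For every smooth projective variety $Y$ of positive dimension, we have
\[
d_{k,\rho}(Y)\le c_{k,\rho}(Y).
\]
Equality holds if the genus zero Gromov--Witten invariants of $Y$ vanish in all classes $\beta$ with $K_Y\cdot\beta<0$. In particular, it holds if $K_Y$ is nef.
\end{proposition}

\begin{proof}
Let $L\in\fm_Y$ be an ample class. The operator $(L\star)^k$ is a matrix with entries in $R_Y$ which specializes to the cup product with $L^k$ at $Q=t=0$. The rank cannot increase under specialization, hence
\[
d_{k,\rho}(Y)\le\dim\big(H(Y)_\rho/L^kH(Y)_\rho\big).
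\]
By the hard Lefschetz theorem, $H(Y)_\rho$ is a direct sum of Jordan blocks for $L$, where a block of size $l$ has one basis vector in each of the degrees $n-l+1,\,n-l+3,\dots,n+l-1$. Such a block contributes $\min\{k,l\}$ to the cokernel of $L^k$. It also has exactly $\min\{k,l\}$ basis vectors in degrees $n-k\le j<n+k$. This gives the inequality.

Assume now that the stated vanishing holds, and let $a\in\fm_Y$ and $\alpha\in H(Y)$ be homogeneous. The coefficient of $Q^\beta\prod_{i\ge1} t_i^{m_i}$ in $a\star\alpha$ is a class of degree
\[
\deg a+\deg\alpha+2K_Y\cdot\beta+\sum_{i\ge1}m_i(\deg\phi_i-2).
\]
If this coefficient is not zero then $K_Y\cdot\beta\ge0$, and so its degree is at least $\deg\alpha+2$. It follows that, for every $a\in\fm_Y\otimes F$, the operator $(a\star)^k$ maps $H^{\ge n-k}(Y)_\rho\otimes F$ into $H^{\ge n+k}(Y)_\rho\otimes F$. Its kernel therefore has dimension at least $c_{k,\rho}(Y)$, and so does its cokernel on $H(Y)_\rho\otimes F$.
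\end{proof}

\subsection{Proof of Theorem~\ref{t:invariance}}
\label{ss:proof}

We first treat a single blow-up, using the notation of Section~\ref{ss:blowups}. We need to know how the exceptional divisor acts at the origin. We denote by $\star_0$ the restriction of the quantum product of $\tY$ to the origin. The following computation is standard.

\begin{lemma}
\label{l:E}
For every divisor class $\xi$ on $Y$ and every $\alpha\in H(\tY)$, we have
\[
\varphi^*\xi\star_0\alpha=\varphi^*\xi\cup\alpha
\quad\text{and}\quad
E\star_0\alpha=E\cup\alpha+q\,P(\alpha),
\]
where $P:=-\iota_*p^*p_*\iota^*$. The operator $P$ vanishes on $\varphi^*H(Y)$ and on $e_l(\gamma)$ for $l<r-2$, and $P(e_{r-2}(\gamma))=e_0(\gamma)$.
\end{lemma}

\begin{proof}
Only the classes $d\ell$ contribute at the origin, where $\ell$ is a line in a fiber of $p$. The first formula follows from the divisor axiom.

By the same axiom, for $d\ge1$ the coefficient of $q^d$ in $E\star_0$ is the correspondence
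\[
-d\,(\mathrm{ev}_1,\mathrm{ev}_2)_*[\overline M_{0,2}(\tY,d\ell)]^{\mathrm{vir}}.
\]
This is a cycle of dimension $n-1+d(r-1)$, where $n=\dim Y$. It is supported on $E\times_CE$, which has dimension $n+r-2$, and hence it vanishes for $d\ge2$. Lines in the fibers of $p$ are unobstructed, since $\cO(E)$ has degree $-1$ on them, and two distinct points of a fiber lie on exactly one line. Thus for $d=1$ the cycle is $-[E\times_CE]$, which acts as $P$.

The last assertion follows from the equality $\iota^*e_l(\gamma)=-\zeta^{l+1}\cup p^*\gamma$.
\end{proof}

The next lemma is the key step. It shows that Iritani's change of variables is compatible with the characters of Lemma~\ref{l:character}.

\begin{lemma}
\label{l:key}
If $Y$ is not uniruled, then $\partial_a\tau_0=\eps_{\tY}(a)$ for every $a\in H(\tY)^G$.
\end{lemma}

\begin{proof}
Let $\lambda:=\eps_Y\circ\Psi_Y$ and $I:=H^{>0}(\tY)$. We apply $\eps_Y$ to the first equation in Theorem~\ref{t:Iritani}\eqref{i:flat}. By Lemma~\ref{l:character} for $Y$, and since $\eps_Y(\eta)=0$, we obtain
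\begin{equation}
\label{eq:lambda}
\lambda(\theta\star\alpha)=z\,\delta\lambda(\alpha)+(\delta\tau_0)\,\lambda(\alpha).
\end{equation}
By Lemma~\ref{l:character} for $\tY$, we have $\theta\star\alpha\in I\otimes\cR$ whenever $\alpha\in I$. Thus \eqref{eq:lambda} restricts to a system of differential equations for $\lambda|_I$. We claim that $\lambda|_I=0$.

\smallskip
\emph{Step 1: vanishing at the origin.} By Theorem~\ref{t:Iritani}\eqref{i:asymp}, the restriction of $\lambda|_I$ to the origin has the form
\[
\sum_{m\in\frac1s\Z,\ m>0}\psi_m\,q^{-m},
\]
where the $\psi_m\colon I\to\CC[z]$ are linear maps. Suppose that they are not all zero, and let $m$ be minimal with $\psi_m\neq0$. Take $\delta=q\partial_q$ in \eqref{eq:lambda}. By \eqref{eq:tau-origin} and Lemma~\ref{l:E}, at the origin the equation reads
\[
-\lambda(E\cup\alpha)-q\,\lambda(P\alpha)=z\,q\partial_q\lambda(\alpha).
\]
The coefficient of $q^{1-m}$ gives $\psi_m(P\alpha)=0$ for all $\alpha\in I$. Taking $\alpha=e_{r-2}(\gamma)$, we get
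\begin{equation}
\label{eq:e0}
\psi_m(e_0(\gamma))=0\quad\text{for all }\gamma\in H(C).
\end{equation}
If $\alpha\in I$ and $P\alpha=0$, then the coefficient of $q^{-m}$ gives
\begin{equation}
\label{eq:step}
\psi_m(E\cup\alpha)=mz\,\psi_m(\alpha).
\end{equation}

For $l<r-2$ we have $E\cup e_l(\gamma)=-e_{l+1}(\gamma)$. Starting from \eqref{eq:e0} and using \eqref{eq:step}, we see by induction on $l$ that $\psi_m$ vanishes on all classes $e_l(\gamma)$. For $\alpha'\in H^{>0}(Y)$ we have $E\cup\varphi^*\alpha'=e_0(\alpha'|_C)$, so the same two equations give $mz\,\psi_m(\varphi^*\alpha')=0$. Since $m\ne0$ and these classes span $I$, we conclude that $\psi_m=0$, a contradiction.

\smallskip
\emph{Step 2: vanishing to all orders.} Fix an ample class $\xi$ on $Y$, and assign to the monomial $Q^\beta\prod\tilde t_i^{\,m_i}$ the weight $\xi\cdot\beta+\sum m_i$. The derivation
\[
\delta:=\delta_\xi+\sum_i\tilde t_i\,\partial_{\tilde\phi_i}
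\]
multiplies each monomial by its weight. By linearity, \eqref{eq:lambda} holds for this $\delta$ with $\theta=\varphi^*\xi+\tilde t$.

Suppose that $\lambda|_I\ne0$, and let $\lambda_w$ be its nonzero component of lowest weight $w$. By Step~1, we have $w>0$. All terms of $\delta\tau_0$ have positive weight, and by Lemma~\ref{l:E} the weight zero part of the operator $\theta\star$ is the cup product with $\varphi^*\xi$. The weight $w$ part of \eqref{eq:lambda} is therefore
\[
\lambda_w(\varphi^*\xi\cup\alpha)=wz\,\lambda_w(\alpha)\qquad(\alpha\in I).
\]
Since $\varphi^*\xi$ is nilpotent, iterating this equation gives $\lambda_w=0$. This contradiction proves the claim.

\smallskip
It follows that $\lambda=\lambda(1)\,\eps_{\tY}$. The element $\lambda(1)$ does not vanish at $z=0$, because $\Psi_Y$ is still surjective there. Taking $\alpha=1$, $\delta=\partial_a$ and $z=0$ in \eqref{eq:lambda}, we get $\eps_{\tY}(a)\,\lambda(1)=(\partial_a\tau_0)\,\lambda(1)$ in the domain $\cR$, and the lemma follows.
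\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:invariance}]
By the weak factorization theorem \cite[Theorem~0.1.1]{AKMW02}, the varieties $Y$ and $Y'$ are connected by a chain of smooth projective varieties in which each step is a blow-up or a blow-down with smooth connected center. None of these varieties is uniruled. We include them, together with the centers, in the collection used to define $G$. This is harmless, since enlarging the collection replaces $G$ with a group that surjects onto it. It therefore suffices to prove that $d_{k,\rho}(\tY)=d_{k,\rho}(Y)$ for a blow-up as in Section~\ref{ss:blowups}.

Let $F$ be the fraction field of $\cR$. It contains $R_{\tY}$, and by Lemma~\ref{l:injective} it also contains $R_Y$. By Remark~\ref{r:field}, both invariants can be computed over $F$, the second one using the product $\star_\tau$.

Let $a\in H(\tY)^G\otimes F$, and write $J(a)=(a',b_1,\dots,b_{r-1})$. Setting $z=0$ in Theorem~\ref{t:Iritani}\eqref{i:flat}, we obtain an isomorphism
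\[
H(\tY)_\rho\otimes F\cong\big(H(Y)_\rho\otimes F\big)\oplus\big(H(C)_\rho\otimes F\big)^{\oplus(r-1)}
\]
which identifies $a\star$ with the direct sum of the operators $a'\star_\tau$ and $b_j\star_{\varsigma_j}$. Hence
\[
\dim\coker(a\star)^k=\dim\coker(a'\star_\tau)^k+\sum_{j=1}^{r-1}\dim\coker(b_j\star_{\varsigma_j})^k .
\]
By Lemma~\ref{l:key}, we have $\eps_Y(a')=\eps_{\tY}(a)$. Since $J$ is an isomorphism, it restricts to a bijection
\[
\fm_{\tY}\otimes F\longrightarrow(\fm_Y\otimes F)\oplus\big(H(C)^G\otimes F\big)^{\oplus(r-1)}.
\]
Therefore the terms in the above sum can be minimized independently of each other. The minimum of the first term is $d_{k,\rho}(Y)$, and the other terms vanish for $b_j=1$.
\end{proof}

\section{Central cohomology}

From now on, $X$ is a smooth minimal model of dimension $n\ge1$, and $Z$ is a smooth projective variety birational to $X$.

\begin{theorem}
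\label{t:central}
For every $k\ge1$ and $m\in\{n-k,\,n-k+1\}$, there is an injective morphism of rational Hodge structures of weight $m$
\[
\bigoplus_{i=0}^{k-1}H^{m+2i}(X,\Q)(i)\hookrightarrow\bigoplus_{i=0}^{k-1}H^{m+2i}(Z,\Q)(i).
\]
In particular, $H^j(X,\Q)$ embeds in $H^j(Z,\Q)$ for $|j-n|\le1$.
\end{theorem}

\begin{proof}
Since $K_X$ is nef, neither $X$ nor $Z$ is uniruled. By Proposition~\ref{p:bounds} and Theorem~\ref{t:invariance}, we have
\begin{equation}
\label{eq:main}
c_{k,\rho}(X)=d_{k,\rho}(X)=d_{k,\rho}(Z)\le c_{k,\rho}(Z)
\end{equation}
for every $\rho$. As $G$ is reductive, there is an injective $G$-equivariant map
\[
\bigoplus_{n-k\le j<n+k}H^j(X)\longrightarrow\bigoplus_{n-k\le j<n+k}H^j(Z).
\]
The space of equivariant maps is defined over $\Q$ and injectivity is a Zariski open condition, so we can choose the map to be rational. It commutes with $h(-1)$, and hence it preserves the parity of degrees.

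Restricting to the degrees with the same parity as $m$, we get an injective map between the two spaces in the statement. Both are pure Hodge structures of weight $m$, and Tate twists do not affect the action of $U(1)$. The map commutes with this action, and is therefore a morphism of Hodge structures.

The case $k=1$ gives the last assertion for $j=n-1$ and $j=n$, and the case $j=n+1$ follows by the hard Lefschetz theorem.
\end{proof}

\begin{remark}
Taking $k>n$, we see that $\sum_{p-q=d}h^{p,q}(X)\le\sum_{p-q=d}h^{p,q}(Z)$ for every $d$. These are the inequalities on Hochschild homology that would follow from a fully faithful functor $D^b(X)\to D^b(Z)$. For smaller $k$, the statement involves the cohomological grading, which Hochschild homology does not record.
\end{remark}

\section{Comparison of motivic integrals}

We now use motivic integration to compare $X$ and $Z$ in low degrees, and combine the result with Theorem~\ref{t:central}.

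\subsection{Log discrepancies}

Fix a smooth projective variety $W$ with birational morphisms $f\colon W\to Z$ and $g\colon W\to X$, and a simple normal crossing divisor $D=\sum D_i$ on $W$, with irreducible strata, which contains both exceptional loci. Write
\[
K_{W/Z}=\sum(a_i-1)D_i\quad\text{and}\quad K_{W/X}=\sum(a_i'-1)D_i .
\]
Thus $a_i$ and $a_i'$ are positive integers, equal to the log discrepancies of $D_i$ over $Z$ and over $X$. The following property is well known.

\begin{lemma}
\label{l:negativity}
We have $a_i\le a_i'$ for all $i$. Equality holds for all $i$ if and only if $K_Z$ is nef.
\end{lemma}

\begin{proof}
The divisor $B:=\sum(a_i'-a_i)D_i$ is linearly equivalent to $f^*K_Z-g^*K_X$, so $-B$ is $f$-nef. Moreover, $f_*B=f_*K_{W/X}$ is effective. Hence $B$ is effective by the negativity lemma \cite[Lemma~3.39]{KM98}. If $K_Z$ is nef, then $B=0$ by symmetry. Conversely, if $B=0$ then $f^*K_Z$ is nef, and so is $K_Z$.
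\end{proof}

\begin{definition}
\label{d:c}
If $K_Z$ is not nef, then we set
\[
c:=\min\{a_i\mid a_i<a_i'\}\quad\text{and}\quad S:=\{i\mid c=a_i<a_i'\}.
\]
\end{definition}

Note that $c\ge1$ and $S\neq\emptyset$.

\subsection{The leading term}

\begin{proposition}
\label{p:leading}
Assume that $K_Z$ is not nef. Then there are isomorphisms of rational Hodge structures
\begin{align*}
H^j(Z,\Q)&\cong H^j(X,\Q)&&\text{for } j<2c,\\
H^{j}(Z,\Q)&\cong H^{j}(X,\Q)\oplus\bigoplus_{i\in S}H^{j-2c}(D_i,\Q)(-c)&&\text{for } j=2c,\ 2c+1 .
\end{align*}
\end{proposition}

\begin{proof}
For an index set $I$, let $D_I^\circ:=\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$. We use the atomic measure on the space of integral valuations \cite[Section~6]{dFL21}, or, equivalently, the change of variables formula on arc spaces \cite{DL99}. Computing the total mass on the model $(W,D)$ gives
\[
[Z]=\sum_I[D_I^\circ]\,(\LL-1)^{|I|}\sum_{m\in\Z_{>0}^I}\LL^{-\sum_{i\in I}m_ia_i},
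\]
and the same formula holds for $[X]$ with $a_i'$ in place of $a_i$. Therefore
\begin{equation}
\label{eq:difference}
[Z]-[X]=\sum_I\sum_{m\in\Z^I_{>0}}[D_I^\circ]\,(\LL-1)^{|I|}\Big(\LL^{-\sum m_ia_i}-\LL^{-\sum m_ia_i'}\Big).
\end{equation}
We apply the realization $[V]\mapsto\sum_j(-1)^j[H^j_c(V,\Q)]$. It takes values in the Grothendieck ring of polarizable Hodge structures, which we complete by allowing series whose weights tend to $-\infty$.

Each class $[D_I^\circ](\LL-1)^{|I|}$ has weights at most $2n$. A term of \eqref{eq:difference} vanishes unless $a_i<a_i'$ for some $i\in I$. In that case we have $\sum m_ia_i'\ge c+1$. We also have $\sum m_ia_i\ge c+1$, except when $I=\{i\}$, $m_i=1$ and $i\in S$. Since $D_i\setminus D_{\{i\}}^\circ$ has dimension at most $n-2$, it follows that
\[
[Z]-[X]\equiv\sum_{i\in S}[D_i]\,\LL^{1-c}\quad\text{modulo weights}\le2n-2c-2 .
\]

The varieties $Z$, $X$ and $D_i$ are smooth and projective, and the category of polarizable Hodge structures is semisimple. Comparing the parts of weight $2n-j$, we obtain
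\[
H^{2n-j}(Z,\Q)\cong H^{2n-j}(X,\Q)\oplus\bigoplus_{i\in S}H^{2n-2-(j-2c)}(D_i,\Q)(c-1)
\]
for all $j\le2c+1$. The proposition follows by Poincar\'e duality.
\end{proof}

\subsection{Characterization of minimal models}

\begin{theorem}
\label{t:characterization}
Let $X$ be a smooth minimal model, and let $Z$ be a smooth projective variety birational to $X$. Then $b(X)\le b(Z)$, and the following are equivalent:
\begin{enumerate}
\item\label{c:nef} $K_Z$ is nef;
\item\label{c:GW} the genus zero Gromov--Witten invariants of $Z$ vanish in all classes $\beta$ with $K_Z\cdot\beta<0$;
\item\label{c:Betti} $b(Z)=b(X)$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a smooth projective $n$-fold $Y$ and $k>n$, we have $\sum_\rho c_{k,\rho}(Y)\dim\rho=b(Y)$. The inequality therefore follows from \eqref{eq:main}.

It is clear that \eqref{c:nef} implies \eqref{c:GW}. If \eqref{c:GW} holds, then \eqref{eq:main} is an equality by Proposition~\ref{p:bounds}, and this gives \eqref{c:Betti}.

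It remains to show that $b(Z)>b(X)$ if $K_Z$ is not nef. Set $\Delta_j:=b_j(Z)-b_j(X)$. By Proposition~\ref{p:leading} and Poincar\'e duality, we have
\[
\Delta_j=0\ \text{ for } j<2c \text{ and for } j>2n-2c,\qquad \Delta_{2n-2c}=\Delta_{2c}=|S|>0 .
\]
In particular, $2c\le n$. We also have
\[
\sum_{2c\le j<2n-2c}\Delta_j\ge0 .
\]
This is trivial if $2c=n$, and otherwise it follows from \eqref{eq:main} with $k=n-2c$. Adding the term $\Delta_{2n-2c}$, we conclude that $b(Z)-b(X)\ge|S|>0$.
\end{proof}

\begin{remark}
The extra summand in degree $2c$ consists of Hodge classes. Applying the same argument to the trivial representation $\rho$ shows that, in Theorem~\ref{t:characterization}, one can replace the total Betti number with the dimension of the space of all rational Hodge classes.
\end{remark}

\begin{example}
The total Betti number cannot be replaced with the Euler characteristic, which is unchanged by blowing up an elliptic curve in a minimal threefold.

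It cannot be replaced with the Picard number either. Suppose that $X$ contains a copy of $\PP^u$ with normal bundle $\cO(-1)^{\oplus(v+1)}$, where $v>u\ge1$, and that the variety $Z$ obtained by the standard antiflip is projective. Then $[Z]-[X]=\LL^{u+1}+\dots+\LL^{v}$. The two varieties have the same Picard number, and $K_Z$ is not nef. In this example $c=u+1$ and $b(Z)-b(X)=v-u$.
\end{example}

\subsection{Individual degrees}

\begin{theorem}
\label{t:degrees}
Let $X$ be a smooth minimal model of dimension $n$, and let $Z$ be a smooth projective variety birational to $X$. If $n\le5$, then for every $j$ there is an embedding of Hodge structures
\[
H^j(X,\Q)\hookrightarrow H^j(Z,\Q).
\]
In particular, $h^{p,q}(X)\le h^{p,q}(Z)$ for all $p$ and $q$. The same holds in any dimension if $K_Z$ is not nef and $n\le2c+3$, where $c$ is as in Definition~\ref{d:c}.
\end{theorem}

\begin{proof}
If $K_Z$ is nef, then the right-hand side of \eqref{eq:difference} vanishes by Lemma~\ref{l:negativity}, and the Hodge structures are isomorphic. Assume then that $K_Z$ is not nef. Since $c\ge1$, it suffices to treat the case $n\le2c+3$.

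By the hard Lefschetz theorem, we may assume that $j\le n$. If $j\ge n-1$, then the embedding is given by Theorem~\ref{t:central}. Otherwise we have $j\le n-2\le2c+1$, and it is given by Proposition~\ref{p:leading}.
\end{proof}

\begin{remark}
The first case that is not covered is that of $H^4$ of a sixfold. Here we obtain the inequalities $b_6(X)\le b_6(Z)$ and $b_4(X)+b_6(X)\le b_4(Z)+b_6(Z)$, but we do not know whether $b_4(X)\le b_4(Z)$ always holds.
\end{remark}

\begin{thebibliography}{AKMW02}

\bibitem[AKMW02]{AKMW02} D.~Abramovich, K.~Karu, K.~Matsuki and J.~W{\l}odarczyk, \emph{Torification and factorization of birational maps}, J. Amer. Math. Soc. \textbf{15} (2002), 531--572.

\bibitem[Bat99]{Bat99} V.~Batyrev, \emph{Birational Calabi--Yau $n$-folds have equal Betti numbers}, New trends in algebraic geometry, London Math. Soc. Lecture Note Ser. 264, 1999, 1--11.

\bibitem[Beh97]{Beh97} K.~Behrend, \emph{Gromov--Witten invariants in algebraic geometry}, Invent. Math. \textbf{127} (1997), 601--617.

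\bibitem[BO02]{BO02} A.~Bondal and D.~Orlov, \emph{Derived categories of coherent sheaves}, Proceedings of the ICM (Beijing, 2002), Vol.~II, 47--56.

\bibitem[dFL21]{dFL21} T.~de Fernex and C.~C.~Lau, \emph{Motivic integration on Berkovich spaces}, arXiv:2103.01811.

\bibitem[DL99]{DL99} J.~Denef and F.~Loeser, \emph{Germs of arcs on singular algebraic varieties and motivic integration}, Invent. Math. \textbf{135} (1999), 201--232.

\bibitem[Iri23]{Iri23} H.~Iritani, \emph{Quantum cohomology of blowups}, arXiv:2307.13555.

\bibitem[Iri26]{Iri26} H.~Iritani, \emph{Notes on the decomposition theorem for blowups}, arXiv:2604.10028.

\bibitem[KKPY25]{KKPY25} L.~Katzarkov, M.~Kontsevich, T.~Pantev and T.~Y.~Yu, \emph{Birational invariants from Hodge structures and quantum multiplication}, arXiv:2508.05105.

\bibitem[Kaw02]{Kaw02} Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002), 147--171.

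\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. 134, 1998.

\bibitem[Kon95]{Kon95} M.~Kontsevich, lecture at Orsay, December 1995.

\bibitem[McL20]{McL20} M.~McLean, \emph{Birational Calabi--Yau manifolds have the same small quantum products}, Ann. of Math. \textbf{191} (2020), 439--579.

\bibitem[Wan98]{Wan98} C.-L.~Wang, \emph{On the topology of birational minimal models}, J. Differential Geom. \textbf{50} (1998), 129--146.

\bibitem[ZZ26]{ZZ26} N.~Zhang and S.~Zhang, \emph{Counterexamples to the inequality part of the DK conjecture in every dimension at least three}, arXiv:2612.01502.

\end{thebibliography}

\end{document}
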